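\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}\newcommand{\z}{\mathbf z}
\newcommand{\q}{\mathfrak q}\newcommand{\ll}{\mathfrak l}\newcommand{\rr}{\mathfrak r}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Cor}{Cor}

\begin{document}
\title{Infinite class field towers with explicit Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every regular prime $p$, in particular for $p=2$, we write down finite presentations of infinite pro-$p$ groups, each of which is the Galois group of the whole Hilbert $p$-class field tower of infinitely many number fields. The groups are obtained by cutting the fundamental group of the moduli space $M_{0,5}$. These towers satisfy the unramified Fontaine--Mazur conjecture, and Boston's strengthening of it, in every dimension.
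\end{abstract}
\maketitle
\tableofcontents

Fix a prime $p$. If $K$ is a number field and $S$ is a finite set of finite places, $K_S$ denotes the largest pro-$p$ extension of $K$ in which only places of $S$ ramify. Thus $K_\emptyset$ is the top of the Hilbert $p$-class field tower. Golod and Shafarevich \cite{GS} proved that $\Gal(K_\emptyset/K)$ can be infinite. Their argument counts the relations of this group without saying what they are. Here we produce infinite towers for which all the relations are known.

Let $m\geq 7$ be a power of $p$ and let $c\geq 16$. Let $\Gamma_{m,c}$ be the pro-$p$ group with generators $x_i$, $i\in\Z/5$, and relations
\begin{gather}
x_ix_{i+1}=x_{i+1}x_i,\qquad x_1x_2^{-1}x_3x_4^{-1}x_5=x_5x_4^{-1}x_3x_2^{-1}x_1,\label{rel1}\\
x_i^m=1,\qquad [x_{i-1},x_{i+1},x_{j_2},\dots,x_{j_c}]=1\quad\text{for all } j_2,\dots,j_c\in\{i-1,i+1\}.\label{rel2}
\end{gather}
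Commutators are left-normed, so the last relations say that $\langle x_{i-1},x_{i+1}\rangle$ is nilpotent of class at most $c$. Suppose that $p$ is regular. We prove the following.
\begin{enumerate}[$(i)$]
\item The group $\Gamma_{m,c}$ is infinite, and $\Gal(K_\emptyset/K)\simeq\Gamma_{m,c}$ for infinitely many number fields $K$.
\item One may replace \eqref{rel2} by any relations that lie in the five subgroups $\langle x_{i-1},x_i,x_{i+1}\rangle$ and make them finite. The resulting group is always the Galois group of a $p$-class field tower (Theorem \ref{main}).
\item For these fields, every continuous representation of $\Gal(K_\emptyset/K)$, of any dimension, over $\overline\Q_p$ or over a complete noetherian local ring, has finite image (Theorem \ref{FM}).
\end{enumerate}

Ozaki \cite{Oz} showed that every \emph{finite} $p$-group is the group of a $p$-class field tower; see also \cite{HMR2}. For infinite groups, with $S$ empty or prime to $p$, no presentation of $\Gal(K_S/K)$ was known in any example, as far as we are aware. This problem was stressed by Boston \cite{Bo2}; see also the survey \cite{Ha}. Labute's theory of mild groups \cite{La1}, recently applied to class field towers by Vogel \cite{Vo}, works with the initial forms of the relations. Hajir, Maire and Ramakrishna \cite{HMR} cut towers by well-chosen deep elements. They obtain infinite quotients with remarkable local properties, but the original relations remain unknown.

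The conjecture of Fontaine and Mazur \cite[Conjecture 5a]{FM} predicts that $\Gal(K_\emptyset/K)$ has no infinite $p$-adic analytic quotient. Boston \cite{Bo1} extended it to representations over complete noetherian local rings with finite residue field. The known cases restrict the dimension or the shape of the representation; see \cite{Bo1,La2,AC} and, for recent progress, \cite{Luo,Fe,dim3}. We know of no infinite tower for which either conjecture had been proved in all dimensions.

Our method is to cut, in the manner of \cite{HMR}, a geometric fundamental group, and to specialize afterwards. The relations \eqref{rel1} present the pro-$p$ fundamental group of $M_{0,5}$, and \eqref{rel2} makes the decomposition groups of five boundary curves finite. Quotients of this kind go back to Nori \cite{No} and Bogomolov--Katzarkov \cite{BK}. The Galois action on such a quotient is finite (\S2), as the formulas of Ihara--Matsumoto \cite{IM} suggest. The corresponding tower is $p$-adically locally constant near the five curves (\S3), so suitable specializations are unramified at $p$. It remains to specialize in such a way that the number field has \emph{no other} unramified $p$-extension (\S\S4--5). For this we use governing fields, as in \cite{Gr,Oz,HMR2}, and Kai's theorem on prime values of linear forms \cite{Kai}, whose use to control a Selmer group we take from Koymans--Pagano \cite{KoP}.

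The closest earlier work is that of Keller--Pagano \cite{KP} and, independently, Chenal (see \cite[\S1.2]{KP}). They apply the Golod--Shafarevich inequality to the fundamental group of a curve over $\Q$, and obtain infinite \'etale towers of arithmetic surfaces with a split section. The idea of passing through a geometric tower with a split point is theirs. They bound the number of relations and do not determine the group.

\medskip
\noindent{\bf Notations}:

$-$ Subgroups of profinite groups are closed, and $\Phi(G)$ is the Frattini subgroup of a pro-$p$ group $G$. Cohomology has coefficients in $\Fp$, and a \emph{character} is an element of $H^1$.

$-$ $G_E$ is the absolute Galois group of a field $E$. If $\rho$ is a homomorphism from the fundamental group of a scheme and $\xi$ is an $E$-point, $\rho_\xi$ is the induced homomorphism from $G_E$. It is defined up to conjugacy.

$-$ A finite place is \emph{tame} if it does not divide $p$. The places above $p$ form the set $S_p$. For a finite set $T$ of finite places, $\OO_T^\times$ is the group of $T$-units.

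$-$ We fix compatible roots of unity of $p$-power order, so that Kummer classes take values in $\Z/p^n$.

\section{Cutting the fundamental group of $M_{0,5}$}

\subsection{The pentagon}\label{pent}
Let
$$X=M_{0,5}=\Spec\Z\big[a,b,1/ab(1-a)(1-b)(a-b)\big].$$
It is the complement of six lines in $\PP^2$. Blowing up their four triple points gives the stable compactification $\overline X$. The boundary is a relative normal crossing divisor with ten components $D_{jk}\simeq\PP^1$, $1\leq j<k\leq5$. Two of them meet exactly when their pairs of indices are disjoint. The group $S_5$ acts transitively on the components, and on the nodes. The curves
$$D_1=D_{45},\quad D_2=D_{12},\quad D_3=D_{34},\quad D_4=D_{15},\quad D_5=D_{23}$$
form a pentagon. Let $D_i^\circ$ be $D_i$ minus its three nodes. We use three standard facts.
\begin{enumerate}[(a)]
\item Every boundary curve meets the pentagon. The divisor $D_1+\dots+D_5$ is anticanonical, hence ample.
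\item $D_i+D_{i+1}$ is the fibre $\lambda=0$ of a forgetful morphism $\lambda:\overline X\to\PP^1$. The function $\lambda$ is a unit on $X$, and $D_{i-1}$ is a section.
\item For each $i$ there are units $u,s,1-s$ on $X$ such that $(u,s)$ are coordinates along $D_i^\circ=\{u=0,\ s\neq0,1\}$. For the exceptional curve above the origin take $u=a$, $s=b/a$, and use $S_5$ for the others.
\end{enumerate}

The group $\pi_1(X(\C))$ is the pure braid group on four strands modulo its centre. Let $\Pi$ be its pro-$p$ completion. In terms of Artin's generators $A_{jk}$, put
$$x_1=A_{12}A_{13}A_{23},\quad x_2=A_{12},\quad x_3=A_{34},\quad x_4=A_{23}A_{24}A_{34},\quad x_5=A_{23}.$$
These are the Dehn twists about the five curves enclosing two consecutive punctures of the five-punctured sphere, and $x_i$ is a loop around $D_i$. They form a basis of $H_1(X(\C),\Z)$. The group
$$\Pi_i=\langle x_{i-1},x_i,x_{i+1}\rangle\subset\Pi$$
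is a decomposition group of $D_i$, that is, the closure of the image of the fundamental group of a punctured tubular neighbourhood of $D_i^\circ$. The element $x_i$ is central in $\Pi_i$. The Kummer characters of $u,s,1-s$ identify $\Pi_i/\Phi(\Pi_i)$ with $\Fp^3$.

Presentations of the following shape are known (compare \cite{MM}). The pro-$p$ statement has a short proof.

\begin{lemm}\label{pres}
The six relations \eqref{rel1} form a presentation of $\Pi$.
\end{lemm}
\begin{proof}
Twists about disjoint curves commute, which gives the first five relations. The centre of the pure braid group is generated by $x_1A_{14}A_{24}A_{34}$. So in $\Pi$ we have
$$A_{12}A_{14}A_{24}=x_2x_1^{-1}x_3^{-1},\qquad A_{24}=x_5^{-1}x_4x_3^{-1}.$$
These two elements commute, by Artin's relations. Cancelling $x_3^{-1}$ on the right gives
$$x_2x_1^{-1}x_3^{-1}x_5^{-1}x_4=x_5^{-1}x_4x_3^{-1}x_2x_1^{-1}.$$
Exchange $x_2$ with $x_1^{-1}$ and $x_5^{-1}$ with $x_4$ on the left, and invert. This is the sixth relation.

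The fibration $X\to M_{0,4}$ makes $\pi_1(X(\C))$ a semidirect product of free groups of ranks $3$ and $2$. Hence $\dim H^2(\Pi)\leq6$. Let $\mathcal F$ be the free pro-$p$ group on the $x_i$. Our six relators are linearly independent in $\Phi(\mathcal F)/\Phi(\mathcal F)^p[\Phi(\mathcal F),\mathcal F]$, since only the last one involves $[x_1,x_3]$. So they normally generate the kernel of $\mathcal F\to\Pi$.
\end{proof}

\subsection{Cuts}
\begin{defi}
A \emph{cut} of $\Pi$ is a quotient $\Gamma=\Pi/N$, where $N$ is the normal subgroup generated by an open subgroup of each of $\Pi_1,\dots,\Pi_5$.
\end{defi}

A cut is finitely presented, because open subgroups of the $\Pi_i$ are finitely generated.

\begin{prop}\label{inf}
For $m\geq7$ and $c\geq16$, the group $\Gamma_{m,c}$ is an infinite cut of $\Pi$, with abelianization $(\Z/m)^5$.
\end{prop}
\begin{proof}
The relators \eqref{rel2} lie in the $\Pi_i$. The image of $\Pi_i$ is nilpotent and generated by three elements of finite order, so it is finite. Thus $\Gamma_{m,c}$ is a cut, and its abelianization is clear.

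We use the refined Golod--Shafarevich theorem (\cite{Vi}, \cite[\S1.2]{HMR}): a pro-$p$ group with $d$ generators and relators of Zassenhaus depth at least $\omega_j\geq2$ is infinite if $1-dt+\sum_jt^{\omega_j}<0$ for some $t\in\,]0,1[$. Here the polynomial is
$$1-5t+6t^2+5t^m+5\cdot2^{c-1}t^{c+1}.$$
At $t=2/5$ it equals $-\frac1{25}+5(\frac25)^m+(\frac45)^c<-0.04+0.0082+0.0282<0$.
\end{proof}

\section{Descent to a number field}

From now on $p$ is regular.

\subsection{The arithmetic fundamental group}\label{arith}
Let $\zeta$ be a root of unity of order $p^2$. Put $k_0=\Q(\zeta)$, $R_0=\Z[\zeta,1/p]$, $\tilde k=(k_0)_{S_p}$ and $\mathcal G=\Gal(\tilde k/k_0)$.

\begin{lemm}\label{reg}
Every finite extension of $k_0$ in $\tilde k$ has a single place above $p$, and class number prime to $p$.
\end{lemm}
\begin{proof}
The field $\tilde k$ is also the maximal pro-$p$ extension unramified outside $p$ of $\Q(\mu_p)$ (of $\Q(i)$ if $p=2$). By regularity, an inertia group at $p$ normally generates the Galois group of this extension. In a pro-$p$ group it must then be the whole group. So $\tilde k/k_0$ is totally ramified at $p$. It contains the Hilbert $p$-class field of each of its finite subextensions, and the lemma follows.
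\end{proof}

The scheme $X$ has the $R_0$-point $(\zeta,\zeta^2)$. By \cite[XIII, 4.3 and 4.4]{SGA}, the quotient of $\pi_1(X_{R_0})$ by the kernel of $\pi_1(X_{\overline\Q})\to\Pi$ is $\Pi\rtimes\pi_1(\Spec R_0)$. The action is trivial on $\Pi/\Phi(\Pi)$, which is dual to the Kummer classes of $a,b,1-a,1-b,a-b$. So it factors through a pro-$p$ group. The maximal pro-$p$ quotient $\Pi^{\rm ar}$ of $\pi_1(X_{R_0})$ therefore fits in an exact sequence
$$1\longrightarrow\Pi\longrightarrow\Pi^{\rm ar}\longrightarrow\mathcal G\longrightarrow1.$$

Normalize $\overline X_{R_0}$ in the corresponding pro-cover, and let $\widetilde X$ be the generic fibre. It is a scheme over $\tilde k$. By Abhyankar's lemma, the finite layers of the normalization are \'etale-locally quotients of Kummer covers. This has two consequences.

First, at most one component above a given boundary curve passes through a given point of $\widetilde X$. So the stabilizer of a point is contained in the stabilizer of each boundary component through it.

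Second, the reduced preimage of an open boundary stratum is \'etale over that stratum. Hence the components above $D_i$, the points above the nodes, and the points above $R_0$-points of $D_i^\circ$ are defined over $p$-extensions of $k_0$ unramified outside $p$, that is, over $\tilde k$. In particular the stabilizer in $\Pi^{\rm ar}$ of a component above $D_i$ meets $\Pi$ in a conjugate of $\Pi_i$. The stabilizers of all these components and points map onto $\mathcal G$.

\subsection{The Galois action is finite}
Let $q\geq p$ be a power of $p$ and let $c'\geq1$. Let $\Lambda$ be the largest quotient of $\Pi$ in which the loops around the ten boundary curves have order dividing $q$ and the $\Pi_i$ are nilpotent of class at most $c'$. The image $A_i$ of $\Pi_i$ in $\Lambda$ is finite, and $\Lambda^{\rm ab}=(\Z/q)^5$.

By \S\ref{pent}(a), every boundary loop is conjugate into some $\Pi_i$. So any quotient of $\Pi$ in which all the $\Pi_i$ have finite image is a quotient of $\Lambda$, once $q$ and $c'$ are large.

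\begin{prop}\label{descent}
There is a finite extension $k_1$ of $k_0$ in $\tilde k$ such that $\Pi\to\Lambda$ extends to a homomorphism $\rho:\pi_1(X_{\OO_{k_1}[1/p]})\to\Lambda$ with the following properties.
\begin{enumerate}[$(i)$]
\item $\rho$ maps each decomposition group of $D_i$ onto a conjugate of $A_i$.
\item The mod $p$ Kummer character of every unit of $X$ factors through $\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
The boundary curves are defined over $\Q$. So $\Pi^{\rm ar}$ preserves the $\Pi$-conjugacy classes of their inertia groups and of the $\Pi_i$, and it normalizes the kernel of $\Pi\to\Lambda$. Let $\Lambda^{\rm ar}$ be the quotient of $\Pi^{\rm ar}$ by this kernel. It is an extension of $\mathcal G$ by $\Lambda$.

Choose successively components $\widetilde D_1,\dots,\widetilde D_5$ of the boundary of $\widetilde X$ above $D_1,\dots,D_5$, with $\widetilde D_i$ meeting $\widetilde D_{i+1}$ for $i\leq4$. Let $B_i\subset\Lambda^{\rm ar}$ be the image of the stabilizer of $\widetilde D_i$. It is an extension of $\mathcal G$ by a conjugate $A_i'$ of the finite group $A_i$. For $i\leq4$, the group $B_i\cap B_{i+1}$ contains the image of the stabilizer of a point above a node, so it maps onto $\mathcal G$. It therefore has finite index in both $B_i$ and $B_{i+1}$. It follows that $\bigcap_jB_j$ is open in each $B_i$.

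This intersection normalizes the five finite groups $A_i'$. So it has an open subgroup $H$ that centralizes them all, meets $\Lambda$ trivially, and is killed by the Kummer characters in $(ii)$. The $A_i'$ generate $\Lambda$, because they do so modulo $\Phi(\Lambda)$. Hence $H$ centralizes $\Lambda$.

The image of $H$ in $\mathcal G$ is open; let $k_1$ be its fixed field. The preimage of $\Gal(\tilde k/k_1)$ in $\Lambda^{\rm ar}$ is $\Lambda\times H$, and we let $\rho$ be the projection to $\Lambda$. Property $(ii)$ holds by the choice of $H$. Property $(i)$ holds because $B_i\cap(\Lambda\times H)=A_i'\times H$.
\end{proof}

The proposition remains true when $k_1$ is enlarged inside $\tilde k$. We assume that $\mu_{pq}\subset k_1$.

\subsection{A projective surface}\label{surf}
Choose an open normal subgroup $U$ of $\Lambda$ that lies in $[\Lambda,\Lambda]$ and meets each $A_i$ trivially. Let $Y$ be the normalization of $\overline X_{k_1}$ in the cover with group $\Lambda/U$ defined by $\rho$. Geometrically, $Y$ dominates the Kummer cover of exponent $q$ of $X$.

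The two loops at a node are part of a basis of $H_1(X(\C),\Z)$. So the inertia groups of $Y\to\overline X$ are $\Z/q$ along the boundary curves and $(\Z/q)^2$ at the nodes. Thus $Y$ is smooth, and near a node the map is $(w_1,w_2)\mapsto(w_1^q,w_2^q)$. The preimage of the boundary has smooth components and normal crossings.

The group $U$ meets every conjugate of every $A_i$ trivially. By purity of the branch locus, $\rho$ induces a homomorphism $\pi_1(Y)\to U$. By Proposition \ref{descent}$(i)$,
\begin{equation}\label{triv}
\text{the $U$-torsor on $Y$ is trivial on every component lying above the pentagon.}
\end{equation}
This triviality holds over $k_1$, and not only over $\overline\Q$. By \S\ref{arith} we may enlarge $k_1$ so that $Y$ has a $k_1$-point above the point $s=\zeta$ of $D_1^\circ$.

\section{The tower at the prime $p$}

Let $F$ be the completion of $k_1$ at its place above $p$.

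\subsection{Local constancy}
Any one finite cover is $p$-adically locally constant. For an infinite pro-$p$ cover the radius of constancy usually shrinks to zero, as it does for the Kummer tower over $\mathbb G_m$. Here it does not. The proof is in the spirit of Mumford's uniformization and of formal patching.

\begin{prop}\label{local}
Let $y\in D_i^\circ(F)$, and let $(u,s)$ be the coordinates of \S\ref{pent}$(c)$. There is a neighbourhood $\Omega$ of $y$ in $\overline X(\overline F)$ with the following property. For every finite extension $E/F$ and every $\xi\in\Omega\cap X(E)$, the image of $\rho_\xi$ lies in a conjugate of $A_i$, and the conjugacy class of $\rho_\xi$ depends only on the class of $u(\xi)$ in $E^\times/E^{\times q}$.
\end{prop}

\begin{proof}
We use two standard facts.

(F1) At a smooth rational point of a variety over a local field, regular functions are convergent power series in local coordinates $t_j$. So for large $n$ the scheme $\Spec\OO[[t_j/p^n]][1/p]$ maps to the variety, and a given morphism from a neighbourhood of the point to a projective space extends to $\Spec\OO[[t_j/p^n]]$.

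(F2) A scheme proper over a complete noetherian local ring has the same finite \'etale covers as its reduced closed fibre \cite[IX, 1.10]{SGA}.

We work over a finite Galois extension $F'/F$, with ring of integers $\OO'$. It is chosen so that the finitely many points, components and $q$-th roots mentioned below are defined over it.

\smallskip
\emph{Step 1: a fibration.} Take $\lambda$ as in \S\ref{pent}(b). Then $\tau=\lambda^{1/q}$ defines a morphism $Y\to\PP^1$. Let $f:Y\to B$ be its Stein factorization, with $B$ a smooth curve. Fix $\tilde y\in Y$ above $y$, and put $o=f(\tilde y)$. The fibre $Z=f^{-1}(o)$ is a connected component of the preimage of $D_i\cup D_{i+1}$. The function $\tau$ vanishes to order one along each component of $Z$, so it is a uniformizer of $B$ at $o$. Some component $W$ above $D_{i-1}$ crosses $Z$ transversally at a smooth point of $Z$. At that point $\tau$ is a local coordinate on $W$.

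Blow up the nodes of $Z$. We keep the name $Y$ for the new surface, and write $Z=\bigcup Z_\alpha$ for the new reduced fibre. Nothing changes near $\tilde y$ or near the chosen point of $W$. Now two components $Z_\alpha$ meet in at most one point, and no three meet. By \eqref{triv}, the $U$-torsor is trivial on $W$ and on every $Z_\alpha$.

\smallskip
\emph{Step 2: an integral model of the dual graph.} Choose sections $g_0,\dots,g_r$ of a high power of an ample line bundle on $Y$, without common zero on $Z$, of the following two kinds. For each node $e$ of $Z$ there is one section that is nonzero at $e$ and vanishes on the components not containing $e$. Each remaining section vanishes on all components but one.

Let $L_\alpha\subset\PP^r_{\OO'}$ be the coordinate subspace cut out by those $g_j$ that vanish on $Z_\alpha$, and put $L=\bigcup L_\alpha$. Then $g=(g_0:\dots:g_r)$ maps $Z_\alpha$ to $L_\alpha$. The intersection $L_\alpha\cap L_\beta$ is a coordinate section if $Z_\alpha$ meets $Z_\beta$, and is empty otherwise.

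A torsor on $Z$ under a finite group, trivial on each $Z_\alpha$, is described by gluing elements at the nodes. The same elements glue the trivial torsors on the $L_\alpha$. So the torsor is the pull-back by $g$ of a Zariski-locally trivial torsor on $L$.

\smallskip
\emph{Step 3: a model of the nearby fibres.} For large $n$ put $R=\OO'[[\tau/p^n]]$ and $Y_R=Y\times_B\Spec R[1/p]$. Using a fixed projective embedding of $Y$ together with $g$, let $\mathcal Y$ be the closure of $Y_R$ in $\PP^{r'}_R\times\PP^r_R$. We claim that, for $n$ large, the second projection maps the reduced closed fibre of $\mathcal Y$ into $L$.

Let $B'$ be an affine neighbourhood of $o$ on which $\tau$ generates the ideal of $o$, and above which $g$ has no base point. The image of $f^{-1}(B')$ in $\PP^r\times B'$ is closed, and its fibre over $o$ lies in $L$. Let $M$ be one of the finitely many monomials generating the ideal of $L$. By the Nullstellensatz, $M^\nu=\tau h$ on this image, for some $\nu\geq1$ and some form $h$ with coefficients in $\OO(B')$. For $n$ large, the coefficients of $\tau h$ lie in $pR$. Then $M^\nu$ vanishes on $\mathcal Y$ modulo $p$, which proves the claim.

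Put $B^*=\Spec R[1/p\tau]$ and $Y^*=Y\times_BB^*$. Increasing $n$, we may assume that $Y^*\to B^*$ is smooth. By (F1) we may also assume that $W$ defines a section $\sigma$ of $Y^*\to B^*$ that extends to $\Spec R\to\mathcal Y$. Fix $n$. It was chosen without reference to any finite quotient of $U$.

\smallskip
\emph{Step 4: comparison of torsors.} Let $\overline U$ be any finite quotient of $U$, and let $\mathcal P$ be the $\overline U$-torsor on $Y$. By Step 2, $\mathcal P|_Z$ comes from a Zariski-locally trivial torsor on $L$. Pull the latter back to the reduced closed fibre of $\mathcal Y$, and lift it by (F2) to a torsor $\mathcal P'$ on $\mathcal Y$. By Hensel's lemma:
\begin{equation}\label{hensel}
\text{$\mathcal P'$ is trivial on any complete local scheme mapping to $\mathcal Y$ with closed point in the closed fibre.}
\end{equation}

By (F2) applied to the closure of $Z$ in $\mathcal Y$, the torsors $\mathcal P$ and $\mathcal P'$ are isomorphic on $Z$. By (F2) again, they are isomorphic on $Y\times_B\Spec F'[[\tau]]$, hence on a geometric fibre of $Y^*\to B^*$. Both are trivial along $\sigma$: the first by \eqref{triv}, the second by \eqref{hensel}.

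The morphism $Y^*\to B^*$ is smooth and proper with geometrically connected fibres, and $B^*$ is connected. So $\pi_1(Y^*)$ is generated by the fundamental group of that geometric fibre together with $\sigma_*\pi_1(B^*)$ \cite[X, 1.4]{SGA}. Two homomorphisms that are conjugate on the first group and trivial on the second are conjugate. Hence $\mathcal P\simeq\mathcal P'$ on $Y^*$.

\smallskip
\emph{Step 5: conclusion.} Put $w=u^{1/q}$ and $s'=s-s(y)$. These are local coordinates on $Y$ at $\tilde y$, and $\tau/w$ is a unit there. For large $n'$ consider
$$\Delta=\Spec\OO_F[[u/p^{qn'},s'/p^{n'}]][1/pu],\qquad\Delta'=\Spec\OO'[[w/p^{n'},s'/p^{n'}]][1/pw].$$
Then $\Delta'\to\Delta$ is a connected Galois cover. By (F1), for $n'$ large and independent of $\overline U$, the scheme $\Delta$ maps to $X$ and $\Delta'$ maps compatibly to $Y^*$. The latter map extends to $\Spec\OO'[[w/p^{n'},s'/p^{n'}]]\to\mathcal Y$. By Step 4 and \eqref{hensel}, $\mathcal P$ is trivial on $\Delta'$ for every $\overline U$. So the restriction of $\rho$ to $\pi_1(\Delta)$ factors through $\Gal(\Delta'/\Delta)$.

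The cover $\Delta'$ stays connected over $\Spec F[[u,s']][1/u]$. The fundamental group of this last scheme maps into a decomposition group of $D_i$. Hence $\rho(\pi_1(\Delta))$ lies in a conjugate of $A_i$.

Let $\Omega$ be the polydisc $|u|<|p|^{qn'}$, $|s'|<|p|^{n'}$. A point $\xi\in\Omega\cap X(E)$ is an $E$-point of $\Delta$, and the fibre of $\Delta'$ above it depends only on $u(\xi)$ modulo $q$-th powers. This finishes the proof.
\end{proof}

\subsection{Six local points}
\begin{coro}\label{six}
There are points $\xi_0,\dots,\xi_5\in X(F)$ with the following properties.
\begin{enumerate}[$(i)$]
\item $\rho_{\xi_0}$ is trivial.
\item For $1\leq i\leq5$, the map $\rho_{\xi_i}$ sends both $G_F$ and its inertia subgroup onto a conjugate of $A_i$.
\item For every finite extension $E/F$, the conjugacy class of $\rho_\xi:G_E\to\Lambda$ is constant for $\xi\in X(E)$ near each $\xi_i$.
\end{enumerate}
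\end{coro}
\begin{proof}
All six points will lie in neighbourhoods given by Proposition \ref{local}, and this gives $(iii)$.

The smooth surface $Y$ has an $F$-point above $D_1^\circ$. Let $\xi_0$ be the image of a nearby $F$-point that is not on the boundary. The image of $\rho_{\xi_0}$ lies in $U$ and in a conjugate of $A_1$, so it is trivial.

Let $\varpi$ be a uniformizer of $F$. The quotient of $F^\times/F^{\times p}$ by the class defining the unramified extension has dimension $[F:\Q_p]+1\geq3$. In this quotient $\varpi$ and $1-\varpi$ are independent. Indeed, $p$-th powers of principal units are $\equiv1\bmod\varpi^2$, and so is a representative of the unramified class.

Take $y\in D_i^\circ$ with $s(y)=\varpi$. Let $\xi_i$ have $s(\xi_i)=\varpi$, with $u(\xi_i)$ very small and in a third independent class. The Kummer characters of $u,s,1-s$ at $\xi_i$ then map inertia onto $\Fp^3$. By Proposition \ref{descent}$(ii)$, these characters factor through $\rho$, and they identify the Frattini quotient of any conjugate of $A_i$ with $\Fp^3$. Together with Proposition \ref{local}, this gives $(ii)$.
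\end{proof}

\section{Choosing the base field}

\subsection{Some class field theory}
In this section $k$ is totally imaginary, contains $\mu_p$, and has class number prime to $p$. Let $T,T'$ be disjoint finite sets of finite places. By class field theory, the characters of $G_k$ unramified outside $T\cup T'$ correspond bijectively to the characters of
$$\prod_{v\in T}k_v^\times\times\prod_{v\in T'}\OO_v^\times$$
that vanish on $\OO_T^\times$. By Chebotarev's theorem, every character of $\OO_T^\times$ is the $p$-th power residue symbol $(\cdot/\ll)$ of infinitely many tame primes $\ll$.

\begin{lemm}\label{cyc}
Suppose that $k_T=k$, and let $\ll\notin T$ be tame. If $k'/k$ is a finite subextension of $k_{T\cup\{\ll\}}$, then $k'$ has no nontrivial $p$-extension unramified outside the places above $T$.
\end{lemm}
\begin{proof}
An inertia group at $\ll$ normally generates $\Gal(k_{T\cup\{\ll\}}/k)$, so it is the whole group. A $p$-extension of $k'$ as in the statement lies in $k_{T\cup\{\ll\}}$. It is then both totally ramified and unramified above $\ll$.
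\end{proof}

\begin{lemm}\label{split}
Let $T$ be finite, and let $\chi$ be a character of $G_k$ unramified outside $T$. There is a cyclic extension $k'/k$ of degree $p$, split at $T$, whose class number is prime to $p$, and such that $\chi$ is not a corestriction from $k'$ unless $\chi=0$.
\end{lemm}
\begin{proof}
As the class number is prime to $p$, the character $\chi$ is the Kummer character of a $T$-unit $\beta$. Choose a character $\phi$ of $\OO_T^\times$ that is nonzero on $\OO_k^\times$, and nonzero at $\beta$ if $\chi\neq0$. This is possible because $\OO_k^\times$ contains a root of unity that is not a $p$-th power, and a vector space is not a union of two proper subspaces.

Choose distinct tame primes $\ll_1,\ll_2\notin T$ with residue symbol $\phi$. There is a character $\theta$ of $G_k$ that is trivial at $T$, is unramified outside $\{\ll_1,\ll_2\}$, and is given on local units by $(\cdot/\ll_1)$ and $-(\cdot/\ll_2)$. Let $k'$ be the field it defines.

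Since $\phi$ is nonzero on $\OO_k^\times$, we have $k_{\{\ll_2\}}=k$. By Lemma \ref{cyc}, the class number of $k'$ is prime to $p$. If $\chi\neq0$, then $\theta\cup\chi$ has nonzero invariant at $\ll_1$, because $\phi(\beta)\neq0$. On the other hand, $\theta\cup\Cor\chi'=\Cor(\theta|_{k'}\cup\chi')=0$ for every character $\chi'$ of $G_{k'}$.
\end{proof}

\subsection{Prescribed completions}
\begin{prop}\label{base}
Let $w_1,\dots,w_n$ be finite places of $k_1$, not necessarily distinct. For each $j$, let $E_j$ be a finite Galois $p$-extension of the completion of $k_1$ at $w_j$. Then there are a finite extension $k/k_1$ and distinct places $v_j\mid w_j$ of $k$, with completions $E_j$, such that $k_T=k$ for $T=\{v_1,\dots,v_n\}$.
\end{prop}
\begin{proof}
By Lemma \ref{reg} we can apply Lemma \ref{split} repeatedly, starting from $k_1$. Taking $\chi=0$, we reach a field $k$ with distinct places $v_j\mid w_j$ of local degree one over $k_1$. Let $T$ be the set of these places.

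Let $H_T(k)$ be the finite-dimensional space of characters unramified outside $T$. Suppose that it contains some $\chi\neq0$, and take $k'$ as in Lemma \ref{split}. Let $T'$ consist of \emph{one} place of $k'$ above each place of $T$. Corestriction is restriction along the map of id\`ele class groups, so it sends $H_{T'}(k')$ to $H_T(k)$. On the local units at $v\in T$, the character $\Cor\chi'$ agrees with $\chi'$ at the chosen place above $v$. So if $\Cor\chi'=0$, then $\chi'$ is everywhere unramified, hence zero. Thus $H_{T'}(k')$ embeds in $H_T(k)$, and the image does not contain $\chi$. After finitely many steps we have $H_T(k)=0$, that is, $k_T=k$.

It remains to enlarge the completions, one cyclic step of degree $p$ at a time. Let $\theta_v$ be a nonzero character of $k_v^\times$ for some $v\in T$. Choose a tame prime $\ll\notin T$ whose residue symbol on $\OO_T^\times$ is $-\theta_v$. There is a global character, unramified outside $T\cup\{\ll\}$, that equals $\theta_v$ at $v$ and is trivial at the other places of $T$. Pass to the field it defines, and keep one place above each place of $T$. By Lemma \ref{cyc}, the condition $k_T=k$ is preserved.
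\end{proof}

\section{The class field tower}

\subsection{Main result}
\begin{theo}\label{main}
Let $p$ be a regular prime and let $\Gamma$ be a cut of $\Pi$. Then there are infinitely many totally imaginary number fields $K$ with
$$\Gal(K_\emptyset/K)\simeq\Gamma.$$
More precisely, there are a power $q$ of $p$, a number field $k$, and infinitely many finite sets $S$ of tame places with $\Gal(k_S/k)\simeq\Gamma\times\Z/q$, such that the fixed field $K$ of $\Gamma$ satisfies $K_\emptyset=k_S$.
\end{theo}

With Proposition \ref{inf}, this proves statements $(i)$ and $(ii)$ of the introduction. The proof takes up the rest of this section. It uses the following result.

\begin{theo}[Kai {\cite[Theorem 1.1]{Kai}}]\label{kai}
Let $k$ be a number field. Let $f_0,\dots,f_r\in\OO_k[X_1,\dots,X_d]$ have degree one, with pairwise linearly independent linear parts. Suppose that no prime ideal divides all the values of $f_0\cdots f_r$ on $\OO_k^d$. Then there is $\mathbf n\in\OO_k^d$ such that the $f_j(\mathbf n)$ generate pairwise distinct prime ideals, all outside any prescribed finite set.
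\end{theo}

Kai gives an asymptotic formula for the number of $\mathbf n$ in a box at which all values are prime. Our two extra requirements remove only the points of a number of hyperplanes that is polylogarithmic in the size of the box, and this is negligible.

\subsection{Some preparation}
Write $\Gamma=\Pi/N$, and put
$$\Gamma^*=\Pi/N^p[N,\Pi],\qquad C_0=N/N^p[N,\Pi].$$
The central subgroup $C_0$ of $\Gamma^*$ is generated by the images of the groups $N\cap\Pi_i$, so it is finite. Hence the $\Pi_i$ have finite image in $\Gamma^*$. Choose $q$ and $c'$ so that $\Lambda$ maps onto $\Gamma^*$, and take $k_1,\rho,F,\xi_i$ as in \S\S2--3.

On $\A^4$ consider the seven linear forms
$$\ell_0,\dots,\ell_6\;=\;z_0,\ z_1,\ z_2,\ z_3,\ z_1-z_3,\ z_2-z_3,\ z_1-z_2.$$
Let $\ell$ be their product and let $V=\{\ell\neq0\}$. We identify $V$ with $X\times\mathbb G_m\times\mathbb G_m$ by
$$\z\mapsto\big((z_1/z_3,z_2/z_3),\,z_3,\,\ell(\z)\big).$$
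Its geometric pro-$p$ fundamental group is $\Pi_V=\Pi\times\Z_p\times\Z_p$. Put
$$G=\Gamma\times\Z/q,\qquad G^*=\Gamma^*\times\Z/p\times\Z/pq.$$
The kernel of $\Pi_V\to G$ is $N_V=N\times\Z_p\times q\Z_p$. We have $G^*=\Pi_V/N_V^p[N_V,\Pi_V]$, and the kernel of $G^*\to G$ is the central subgroup
$$C=C_0\times\Z/p\times q\Z/pq\Z.$$

The map $\rho$ and the Kummer classes of $z_3$ and $\ell$ define
$$\varphi^*:\pi_1(V_{\OO_{k_1}[1/p]})\longrightarrow G^*,$$
which extends $\Pi_V\to G^*$. Let $\varphi$ be its composite with $G^*\to G$.

Let $\gamma_j\in G^*$ be the image of a loop around $\ell_j=0$. The seven $\gamma_j$ form a basis of $G^*/\Phi(G^*)$, and $\gamma_j^{pq}=1$. The image of $\gamma_j$ in $G$ has the form $(\delta_j,1)$ with $\delta_j^q=1$. So it generates a subgroup that meets $\Gamma$ trivially. Abhyankar's lemma gives:

\begin{enumerate}
\item[(A)] Let $v$ be tame and let $\z\in\A^4(\OO_v)$. Suppose that $\ell_j(\z)$ has valuation $n\geq0$ and that the other six forms are units at $\z$. Then $\varphi^*_\z$ maps inertia onto the subgroup generated by a conjugate of $\gamma_j^n$.
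\end{enumerate}

\subsection{The local conditions}\label{cond}
We list finitely many local fields, each with a point of $V$. The stated properties persist at all nearby points, by Corollary \ref{six}$(iii)$ in case (1), and by inspection in cases (2) and (3).

\smallskip
(1) \emph{Five wild places.} For $1\leq i\leq5$, let $E_i/F$ be the field cut out by the composite of $\rho_{\xi_i}$ with $\Lambda\to\Gamma$. It is a finite Galois $p$-extension. Take the point $(\xi_i,1,1)\in V(E_i)$. At this point $\varphi$ is trivial. By Corollary \ref{six}$(ii)$, $\varphi^*$ maps the inertia group of $E_i$ onto the intersection of $C_0$ with the image of $\Pi_i$. These five subgroups generate $C_0$.

\smallskip
(2) \emph{Two tame places.} Take a tame place $w$ of $k_1$, a uniformizer $\varpi$ at $w$, and $\xi\in X(\OO_w)$. Use the points $(\xi,\varpi,1)$ and $(\xi,1,\varpi^q)$. At these points $\varphi$ is unramified, and $\varphi^*$ maps inertia onto the second, respectively the third, factor of $C$.

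\smallskip
(3) \emph{One tame place for each geometrically nontrivial class.} The group $H^2(G)$ is finite, since $G$ is finitely presented. Let $\varepsilon\in H^2(G)$ have nonzero image in $H^2(\Pi_V)$. We claim that there are a tame place $w$ of $k_1$ and a point $\z\in\A^4(\OO_w)$ such that one $\ell_j(\z)$ is a uniformizer, the other six are units, and the pull-back of $\varepsilon$ by $\varphi_\z$ is nonzero.

The argument is that of Harari's formal lemma \cite[\S2.1]{Har}. Through $\varphi$, the class $\varepsilon$ gives an element of $H^2_{\text{\'et}}(V_{k_1})$. It remains nonzero over $\overline\Q$, because $H^2(\Pi_V)$ injects into $H^2_{\text{\'et}}(V_{\overline\Q})$. The complement in $\A^4_{\overline\Q}$ of a closed subset of codimension two has trivial $H^2$. So, by the Gysin sequence, the residue of our class along some hyperplane $\ell_j=0$ is a geometrically connected $\Z/p$-cover of the open stratum of that hyperplane. By the Lang--Weil estimate, for almost all $w$ this stratum has a point over the residue field that does not split in the cover. Lift it to a point $\z$ at which $\ell_j$ is a uniformizer. The residue of the pull-back of $\varepsilon$ is then the Frobenius of that point, which is nonzero. This proves the claim.

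\smallskip
Apply Proposition \ref{base} to this list. We obtain a field $k$, and a set $T$ consisting of places $v_1,\dots,v_5$ for (1), places $v_6,v_7$ for (2), and places $v_\varepsilon$ for (3). Their completions are the prescribed fields, and
\begin{equation}\label{kT}
k_T=k.
\end{equation}
In particular the class number of $k$ is prime to $p$. We add one more condition.

\smallskip
(4) \emph{The other wild places.} At each $v\in S_p\setminus T$ take the point $(\xi_0,1,1)\in V(k_v)$. Near it, $\varphi^*$ is trivial on $G_{k_v}$.

\subsection{The global point}
Put $\Sigma=T\cup S_p$, and for $v\in\Sigma$ let $\z_v$ be the point chosen above. Let $\mathfrak a_j=\prod_{v\in\Sigma}v^{v(\ell_j(\z_v))}$. The class number is prime to $p$, so there are distinct large primes $\rr_0,\dots,\rr_6\notin\Sigma$ such that each $\mathfrak a_j\rr_j^{pq}$ is principal, say equal to $(a_j)$. At $\rr_j$ choose an integral local point where $\ell_j$ has valuation $pq$ and the other forms are units. By (A), $\varphi^*$ is unramified there. Put $\Sigma'=\Sigma\cup\{\rr_0,\dots,\rr_6\}$.

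By strong approximation there is $\z^0\in k^4$, integral outside $\Sigma'$ and very close to the chosen points at $\Sigma'$. Let $\mu$ generate a high power of $\prod_{v\in\Sigma'}v$. The polynomials
$$f_j(\mathbf n)=\ell_j(\z^0+\mu\mathbf n)/a_j$$
have coefficients in $\OO_k$ and pairwise independent linear parts. Their values are units at $\Sigma'$. At any other prime the residue field contains $\mu_{p^2}$, so it has at least five elements and $V$ has a point over it. Thus Theorem \ref{kai} applies.

We obtain a point $\z=\z^0+\mu\mathbf n\in V(k)$ that satisfies all the local conditions, and distinct primes $\q_0,\dots,\q_6\notin\Sigma'$, as large as we like, such that $\ell_j(\z)$ generates $\q_j$ away from $\Sigma'$. Put
$$S=\{\q_0,\dots,\q_6\}\cup\{v_\varepsilon\}_\varepsilon.$$
This set is tame. By (A) and \S\ref{cond}, we have the following.
\begin{enumerate}[(a)]
\item $\varphi^*_\z:G_k\to G^*$ is unramified outside $S\cup T$, and $\varphi_\z$ is unramified outside $S$.
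\item Inertia at $\q_j$ maps onto the subgroup generated by a conjugate of $\gamma_j$. So $\varphi^*_\z$ is surjective. Inertia at $v_\varepsilon$ also maps onto the subgroup generated by a conjugate of some $\gamma_j$.
\item The images under $\varphi_\z^*$ of the inertia groups at $v_1,\dots,v_7$ generate $C$. These places are not in $S$.
\item If $\varepsilon\in H^2(G)$ inflates to zero in $H^2(G_k)$, then it inflates to zero in $H^2(\Pi_V)$.
\end{enumerate}

\subsection{There is no other extension}
\begin{prop}\label{iso}
The map $\varphi_\z$ induces an isomorphism $\Gal(k_S/k)\simeq G$.
\end{prop}
\begin{proof}
By (a) and (b), it induces a surjection. Suppose that the kernel is nontrivial. As $\Gal(k_S/k)$ is a pro-$p$ group, this kernel has a nonzero character invariant under conjugation. View it as a character $\theta\in H^1(\mathcal K)^G$, where $\mathcal K=\ker(\varphi_\z:G_k\to G)$. It vanishes on the inertia groups at all places outside $S$.

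Let $\varepsilon\in H^2(G)$ be the transgression of $\theta$. It dies in $H^2(G_k)$, hence in $H^2(\Pi_V)$ by (d). So it is the transgression of some
$$\psi\in H^1(N_V)^G=\operatorname{Hom}(C,\Fp).$$
The map $\varphi^*_\z$ sends $\mathcal K$ to $C$. By functoriality, $\psi\circ\varphi^*_\z$ also has transgression $\varepsilon$. Therefore $\theta-\psi\circ\varphi^*_\z$ is the restriction to $\mathcal K$ of a character $\chi$ of $G_k$. By (a), $\chi$ is unramified outside $S\cup T$.

The maximal pro-$p$ quotient of inertia at $\q_j$ is procyclic, and the $\gamma_j$ form a basis of $G^*/\Phi(G^*)$. So by (b) there is $\eta\in H^1(G^*)$ such that $\chi-\eta\circ\varphi^*_\z$ is unramified at $\q_0,\dots,\q_6$. This difference is unramified outside $T$, so it vanishes by \eqref{kT}. Hence, on $\mathcal K$,
$$\theta=(\psi+\eta|_C)\circ\varphi^*_\z.$$
Now $\theta$ vanishes on the inertia groups at $v_1,\dots,v_7$. By (c), $\psi+\eta|_C=0$. So $\theta=0$, a contradiction.
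\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K\subset k_S$ be the fixed field of $\Gamma\subset G$. It is cyclic of degree $q$ over $k$. By (b), every inertia group of $k_S/k$ meets $\Gamma$ trivially. So $k_S/K$ is unramified, and $k_S\subset K_\emptyset$. Conversely, $K_\emptyset/k$ is a Galois pro-$p$ extension unramified outside $S$, so $K_\emptyset\subset k_S$. Hence $\Gal(K_\emptyset/K)=\Gamma$.

The extension $K/k$ is ramified at the primes $\q_j$, which can be taken arbitrarily large. So we obtain infinitely many fields $K$.
\end{proof}

\section{The conjectures of Fontaine--Mazur and Boston}

\subsection{Linear representations}
We use the following result on complex projective varieties, which goes back to Lasell--Ramachandran \cite{LR}. In the form below it is part of \cite[Theorem 3.49]{DYK} over $\C$, and of \cite[Theorem A]{DY} in positive characteristic.

\begin{theo}\label{shaf}
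Let $Y$ be a smooth complex projective variety, and let $Z\subset Y$ be a connected closed algebraic subset. Let $r$ be a semisimple representation of $\pi_1(Y)$ over $\C$, or any finite-dimensional representation over a field of positive characteristic. If $r$ has finite image on the fundamental group of the normalization of each irreducible component of $Z$, then it has finite image on $\pi_1(Z)$.
\end{theo}

\begin{theo}\label{FM}
Let $K$ be one of the fields of Theorem \ref{main}. Let $R$ be a commutative noetherian Hausdorff topological ring, for instance $\overline\Q_p$ or a complete noetherian local ring. Then every continuous representation $r:\Gal(K_\emptyset/K)\to\GL_n(R)$ has finite image.

In particular, for every regular prime $p$ there are infinite $p$-class field towers whose Galois groups satisfy the conjectures of Fontaine--Mazur and of Boston in all dimensions.
\end{theo}
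\begin{proof}
Identify $\Gal(K_\emptyset/K)$ with $\Gamma$, which is a quotient of $\Lambda$, and take $Y$ as in \S\ref{surf}. The topological fundamental group $\pi=\pi_1(Y(\C))$ has dense image in an open subgroup of $\Gamma$. Let $Z\subset Y(\C)$ be the full preimage of the pentagon. It is the support of an ample divisor, by \S\ref{pent}(a). By the Lefschetz theorem, $Z$ is connected and $\pi_1(Z)\to\pi$ is surjective. By \eqref{triv}, the fundamental group of each component of $Z$ has trivial image in $\Gamma$.

Let $\mathfrak p$ be a minimal prime of $R$. Since $\pi$ is finitely generated, its representation over $R/\mathfrak p$ is defined over a finitely generated field. In characteristic zero, embed this field in $\C$. In either characteristic, Theorem \ref{shaf} shows that the semisimplification has finite image. So the image of $\pi$ in $\GL_n(R/\mathfrak p)$ is virtually unipotent.

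The ring $R$ has finitely many minimal primes, and its nilradical is nilpotent. Hence $r(\pi)$ is virtually solvable. By density, so is the pro-$p$ group $\Gamma/\ker r$. Finally, every open subgroup of $\Gamma$ has finite abelianization, by the finiteness of class numbers. A virtually solvable quotient of such a group is finite.
\end{proof}

\subsection{Comments}
Regularity of $p$ is used only in Lemma \ref{reg}. Our fields contain $\mu_p$, so for irregular $p$ their towers also contain the tower of $\Q(\mu_p)$. We do not obtain an explicit group in that case.

The groups are explicit, but the fields are produced by Chebotarev's theorem and by Theorem \ref{kai}. We give no bound for their degrees or discriminants.

Theorem \ref{FM} concerns the $p$-class field towers constructed here. It does not treat unramified representations of $G_K$ whose image is not a pro-$p$ group, and the Fontaine--Mazur conjecture for an arbitrary tower remains open.

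\end{document}
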